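\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}

\title[The side of holomorphic extension]{Hypo-ellipticity and the side of holomorphic extension for $CR$ functions in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a necessary and sufficient condition for the $CR$ functions on a smooth hypersurface of finite type of $\C^2$ to extend holomorphically to a prescribed side, and hence for hypo-ellipticity at a point. It depends on a jet whose order is exponential in the type, and this growth cannot be avoided. We apply it to weakly pseudo-concave hypersurfaces.
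\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A $CR$ manifold has property $(H)$ when its $CR$ distributions are smooth. Nacinovich and Porten showed in \cite{NP16} that $(H)$ yields the maximum modulus principle, and deduced it from weak concavity conditions on the Levi form, improving on \cite{AHNP1,HN00}. For embedded $CR$ manifolds it is equivalent to holomorphic extendability of $CR$ functions to full neighborhoods (see \cite{NP15}). The concavity conditions of these papers, like those of \cite{AHNP2,NP24}, are only sufficient, and it is stressed in \cite{AHNP2} that a characterization is missing even for real analytic hypersurfaces. By \cite{Tr86} one knows exactly when the $CR$ functions on a hypersurface extend to \emph{some} side. The difficulty is to tell \emph{which} side.

This is a classical question already in $\C^2$. At a point of finite type $m$ a hypersurface has an equation $\im w=P(z)+\cdots$, with $P$ homogeneous of degree $m$. The case $m=2$ is Lewy's theorem \cite{Le56}; for higher type see \cite{BF78,BP85}. Baouendi and Treves \cite{BT84} proved extension under the \emph{sector property} of $P$. Forn{\ae}ss and Rea \cite{FR85} showed that this is not necessary. They introduced a condition on the values of $P$ on several rays (see also \cite{BZZ}), and related non-extendability to the subharmonic minorants of $P$. These criteria only involve $P$. They leave out the borderline case, where $P$ has homogeneous subharmonic minorants but no strict one.

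In this paper we solve the problem for all smooth hypersurfaces of finite type of $\C^2$, and thus for all real analytic ones. Extension to a given side fails if and only if the hypersurface is supported on that side by a \emph{fan}: a finite cycle of pieces of holomorphic curves, lying over sectors and crossing each other in a convex way. Fans replace the supporting complex curves, which by \cite{KN73} need not exist. Their existence is decided by explicit sign tests on the Taylor polynomial of degree
\begin{equation}\label{k}
 k=k(m)=m\cdot\max\{1,\,2^{\lfloor m/2\rfloor-2}\}.
\end{equation}
The key observation is that three-ray inequalities, of the kind used in \cite{FR85} for $P$, reappear at each higher order, but only on the rays where all the previous ones were equalities. These rays must be more and more closely spaced, and this stops the process.

The paper is organized as follows. In \S\ref{s1} we fix the notation and define fans. In \S\ref{s2} we describe the tests and state the main result, Theorem~\ref{main}. In \S\ref{s3} we collect some estimates for subharmonic functions in sectors. In \S\ref{s4} we solve the linear inequalities which arise at each order; resonances between angles and orders produce logarithmic terms. In \S\ref{s5} we prove that $CR$ functions extend when a test fails, and in \S\ref{s6} we construct a fan, and a singular $CR$ distribution, when none does.

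In \S\ref{s7} we show that, for even $m\ge6$, the order \eqref{k} cannot be lowered by more than two (Example~\ref{sharp}). We also characterize $(H)$ for a class of weakly pseudo-concave hypersurfaces (Proposition~\ref{weak}). It follows that any general criterion for $(H)$ must involve derivatives of the Levi form of an order exponential in the type. We do not treat general hypersurfaces of $\C^n$, $n>2$, nor smooth ones of infinite type.

\section{Hypersurfaces of $\C^2$: preliminaries and notation}\label{s1}
Let $M$ be a smooth real hypersurface of $\C^2$, of finite type $m$ at $0$. In suitable holomorphic coordinates $z$, $w=u+iv$, we have
\begin{equation}\label{M}
 M=\{v=\varphi(z,u)\},\qquad \varphi(z,u)=P(z)+O(|z|^{m+1}+|z||u|+u^2),
\end{equation}
where $P$ is a real homogeneous polynomial of degree $m$ which is not harmonic. We set $\Omega^\pm=\{\pm(v-\varphi)>0\}$, $z=re^{i\theta}$ and $P(z)=r^mp(\theta)$. We denote by $\varphi_k$ the Taylor polynomial of $\varphi$ of degree $k=k(m)$. Estimates are meant for small $r$, and $\epsilon,\delta,C$ are positive constants which may change from line to line.

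\begin{defn}
We say that $M$ has \emph{property $(E)$} if, for every neighborhood $U$ of $0$, each holomorphic function on $U\cap\Omega^+$ continues holomorphically to a neighborhood of $0$.
\end{defn}
The same definition applies in $\C^n$. A germ of $CR$ distribution is a difference of boundary values from $\Omega^+$ and $\Omega^-$ (see \cite{AH72}). Hence $(E)$ implies that all germs at $0$ of $CR$ distributions extend to $\Omega^-$. The converse will follow from Proposition~\ref{sing}. The two sides are exchanged by $w\mapsto-w$. A real analytic hypersurface which is not of finite type at $0$ contains a complex curve $\{f=0\}$ through $0$, and $1/f$ shows that $(E)$ fails on both sides.

\subsection*{Trigonometric convexity}
For $s>0$, an \emph{$s$-sinusoid} is a function $\im(be^{is\theta})$, with $b\in\C$. A real function $h$ on an open interval is \emph{$s$-convex} if, on each subinterval of length $<\pi/s$, it lies below the $s$-sinusoid which interpolates it at the endpoints. Equivalently, $r^sh(\theta)$ is subharmonic. We recall (see \cite[Ch.~I]{Lev}) that $h$ is then continuous and has at each $\theta_0$ a \emph{supporting} sinusoid, equal to $h$ at $\theta_0$ and $\le h$ for $|\theta-\theta_0|\le\pi/s$. In particular,
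\begin{equation}\label{smp}
 h\le0,\quad h(\theta_0)=0\quad\Longrightarrow\quad h\equiv0.
\end{equation}

\subsection*{Curves and fans}
By a \emph{curve} we mean a finite sum
\[
 H(z)=az^m+{\sum}\, b_{s,l}\,z^s(\log z)^l,\qquad s>m,\quad l=0,1,2,\dots,
\]
regarded as a function of $r>0$ and $\theta\in\R$. The height of $M$ above $\{w=H(z)\}$ is, up to $O(r^{k+1})$,
\[
 \Gamma_H=\varphi_k(z,\re H)-\im H=r^mq_H(\theta)+o(r^m),\qquad q_H=p-\im(ae^{im\theta}).
\]
As $r^mq_H$ is a nonzero binary form, $q_H$ has at most $m$ zeros, with multiplicity, in a half-open interval of length $\pi$. For two curves $H,G$ we have
\begin{equation}\label{lin}
 \Gamma_{H+G}=\Gamma_H-\im G+O(r|G|).
\end{equation}
We say that $H'$ \emph{overtakes} $H$ at $\vartheta$ if, for some $b>0$, $s\ge m$ and $l\ge0$,
\begin{equation}\label{kink}
 H'-H=(b+o(1))\,(ze^{-i\vartheta})^s\,(\log(1/r))^l .
\end{equation}
Then $\im(H'-H)$ is negative a little before $\vartheta$ and positive a little after.

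\begin{defn}
A \emph{fan} over a compact interval consists of a subdivision $\vartheta_0<\dots<\vartheta_n$ of it and of curves $H_1,\dots,H_n$ such that $H_{j+1}$ overtakes $H_j$ at $\vartheta_j$ for $0<j<n$, and, for some $\kappa<k+1$ and all $j$,
\begin{equation}\label{below}
 \Gamma_{H_j}\ge\epsilon\, r^\kappa\quad\text{for $\theta$ in a neighborhood of $[\vartheta_{j-1},\vartheta_j]$.}
\end{equation}
It is a \emph{supporting fan of $M$} if $\vartheta_n=\vartheta_0+2\pi$ and $H_1(r,\theta-2\pi)$ overtakes $H_n$ at $\vartheta_n$.
\end{defn}

\subsection*{An auxiliary function}
The following function will absorb the dependence of $\varphi$ on $u$. With $\nu=k+2$ and $\alpha=\nu/(\nu-1)\in(1,2)$, set
\[
 \chi(\omega)=\im\omega+\nu|\im\omega|^\alpha-|\omega|^\alpha,\qquad\omega\in\C .
\]
It is of class $C^1$ and subharmonic, since $\Delta\chi=\alpha^2(|\im\omega|^{\alpha-2}-|\omega|^{\alpha-2})\ge0$. We have
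\begin{equation}\label{chi}
 \chi(\omega+\omega')=\chi(\omega)+\im\omega'+O\big((|\omega|+|\omega'|)^{\alpha-1}|\omega'|\big).
\end{equation}

\begin{lem}\label{est}
There is $\delta_0>0$ such that, for either sign, for every curve $H$, and for $|w|\le\delta_0$,
\[
 \pm(v-\varphi(z,u))\le0\quad\Longrightarrow\quad\chi(\pm(w-H(z)))\le\pm\Gamma_H+C|\Gamma_H|^\alpha+Cr^{k+1}.
\]
Moreover $\chi(\pm w)<0$ if $\pm(v-\varphi(0,u))\le0$ and $0<|w|\le\delta_0$.
\end{lem}
\begin{proof}
Write $\pm(w-H)=t+iy$. Since $\partial\varphi/\partial u=O(|z|+|u|)$, we have
\[
 y\le\pm\Gamma_H+C(r+|t|)|t|+Cr^{k+1}.
\]
Near $0$ the function $y+\nu|y|^\alpha$ is increasing, with derivative $\le2$. By Young's inequality, $2C(r+|t|)|t|-|t|^\alpha\le C'r^\nu$ for small $t$. This gives the first claim. For $z=0$ we obtain $\chi(\pm w)\le2Cu^2-|w|^\alpha<0$.
\end{proof}

\section{Critical configurations and the $(H)$ property}\label{s2}
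For a finite $K\subset\R$ we denote by $I_K$ its convex hull, by $\ell(K)$ the length of $I_K$, and by $d(K)$ the largest distance between consecutive points. We call $K$ \emph{$s$-critical} if
\[
 d(K)<\pi/s\le\ell(K).
\]
Then $K$ has at least three points.

An \emph{$s$-triple} is a set $T=\{\theta_a<\theta_b<\theta_c\}$ with $d(T)\le\pi/s<\ell(T)$. For $\lambda<s$ close to $s$ the numbers
\[
 \sin\lambda(\theta_c-\theta_b),\qquad-\sin\lambda(\theta_c-\theta_a),\qquad\sin\lambda(\theta_b-\theta_a)
\]
are positive. Dividing them by their sum we obtain a vector $\mu^T(\lambda)$, which is analytic at $\lambda=s$. Its value $\mu^T=(\mu^T_a,\mu^T_b,\mu^T_c)$ at $s$ gives the \emph{weights} of $T$. They are $(\frac14,\frac12,\frac14)$ when $\ell(T)=2\pi/s$. For a family $c=(c_j)$ of real numbers we write $\langle\mu^T,c\rangle=\sum_{j=a,b,c}\mu^T_jc_j$.

If $\theta_j$ is a zero of $q_H$ near which $q_H\ge0$, we set
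\[
 e^H_j(r)=\min\{\Gamma_H(re^{i\theta})\mid\theta\text{ in a small fixed neighborhood of }\theta_j\}.
\]
We call $H$ \emph{algebraic} if it has no logarithms and its exponents, other than $m$, are rational and $\ge m+1$. Then $\Gamma_H=r^mq_H+O(r^{m+1})$ and $q_H\ge\epsilon|\theta-\theta_j|^m$ near $\theta_j$. Hence $e_j^H=O(r^{m+1})$, and the minimum is attained at $\theta=\theta_j+O(r^{1/m})$. As the data are semi-algebraic, $e^H_j$ is a convergent Puiseux series, and the minimum is attained along an arc $\gamma^H_j$ on which $\theta$ is a Puiseux series in $r$. If also $H'=H+bz^s$ is algebraic, with $s>m$, then \eqref{lin} gives
\begin{equation}\label{step}
 e_j^{H'}=e_j^H-\im(be^{is\theta_j})\,r^s+O(r^{s+1/m}).
\end{equation}

\begin{defn}\label{conf}
\emph{Critical configurations} $(K,H,s)$, of \emph{level} $s$, are defined recursively. Those of level $m$ are the $(K,az^m,m)$ for which $K$ is $m$-critical, and $q_{az^m}$ vanishes on $K$ and is $\ge0$ on a neighborhood of $I_K$.

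Let $(K,H,s_0)$ be a critical configuration, with $K=\{\theta_j\}$. Its \emph{next order} $s$ is the least of $\pi/d(K)$ and of the orders of the series $e^H_j$. Write
\[
 e^H_j(r)=c_jr^s+o(r^s).
\]
\begin{itemize}
\item The configuration \emph{passes its test} if $\langle\mu^T,c\rangle\ge0$ for all $s$-triples $T\subset K$.
\item A point $\theta_j\in K$ is \emph{binding} if it has a positive weight in an $s$-triple $T\subset K$ with $\langle\mu^T,c\rangle=0$.
\item If $K'\subset K$ is an $s$-critical set of binding points and $\im(be^{is\theta_j})=c_j$ on $K'$, then $(K',H+bz^s,s)$ is a critical configuration, called a \emph{successor} of $(K,H,s_0)$.
\end{itemize}
\end{defn}
By induction and \eqref{step}, $H$ is algebraic and $e_j^H=o(r^{s_0})$ on $K$, so that $s>s_0$. Indeed $b\ne0$ only if $s$ is an exponent of some $e^H_j$. Note that $b$ is determined by $K'$.

\begin{lem}\label{finite}
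For a critical configuration $(K,H,s_0)$ we have $\ell(K)<\pi$ and $\#K\le m/2$, and its next order is $\le k$. It has only finitely many descendants.
\end{lem}
\begin{proof}
If an $m$-critical set had length $\ge\pi$, it would have more than $m$ points in a half-open interval of length $\pi$. So $\ell(K)<\pi$ at level $m$, and $\#K\le m/2$ because the zeros are multiple.

Let $K'$ belong to a successor, with $N=\#K$ and $N'=\#K'$. Since $\ell(K')\ge\pi/s\ge d(K)$, we have
\[
 \ell(K)\le\ell(K')+(N-N')\,d(K)\le2^{N-N'}\ell(K').
\]
By induction, $\ell(K)\ge2^{N-\lfloor m/2\rfloor}\pi/m$ for all configurations. As $N\ge3$,
\[
 s\le\pi/d(K)\le(N-1)\pi/\ell(K)\le m(N-1)2^{\lfloor m/2\rfloor-N}\le k .
\]
Each configuration has finitely many successors, so it remains to exclude an infinite chain. Along it the levels would increase to a limit $s_\infty$, and $K$ would be eventually constant. From then on each level is $<\pi/d(K)$, and hence is an exponent of one of the $e_j^H$. By \eqref{step}, once the level exceeds $s_\infty-1/m$, each step removes a term of order $\le s_\infty$ from these series and creates none. There are only finitely many such terms.
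\end{proof}

\begin{thm}\label{main}
Let $M\subset\C^2$ be a smooth hypersurface, of finite type $m$ at $0$, given by \eqref{M}. The following are equivalent:
\begin{enumerate}
\item[$(i)$] $M$ does not have property $(E)$;
\item[$(ii)$] $p$ has a $2\pi$-periodic $m$-convex minorant, and every critical configuration passes its test;
\item[$(iii)$] $M$ has a supporting fan.
\end{enumerate}
In particular, $(E)$ only depends on the Taylor polynomial of $\varphi$ of degree $k(m)$.
\end{thm}

\begin{cor}\label{H}
The following are equivalent:
\begin{enumerate}
\item[$(a)$] all germs at $0$ of $CR$ distributions on $M$ are smooth;
\item[$(b)$] they all extend holomorphically to a neighborhood of $0$ in $\C^2$;
\item[$(c)$] condition $(ii)$ fails both for $\varphi(z,u)$ and for $-\varphi(z,-u)$.
\end{enumerate}
If they do not hold, there is a $CR$ distribution near $0$ whose singular support is $\{0\}$.
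\end{cor}
The proofs will be completed in \S\ref{s6}. The next lemma shows that the configurations of level $m$ can be read off from any one minorant of $p$.

\begin{lem}\label{base}
If $(K,H,m)$ is a critical configuration and $h\le q_H$ is $m$-convex on $\R$, then $h=0$ on $I_K$.
\end{lem}
\begin{proof}
Since $h\le0$ on $K$ and $d(K)<\pi/m$, we have $h\le0$ on $I_K$. Let $\theta_1=\min K$, so that $\theta_1+\pi/m\in I_K$. A supporting sinusoid at $\theta_1$ shows that $h(\theta_1)+h(\theta_1+\pi/m)\ge0$. Hence $h(\theta_1)=0$. This sinusoid lies below $q_H$, which has a multiple zero at $\theta_1$, and so it is identically zero. Thus $h=0$ on $[\theta_1,\theta_1+\pi/m]$, and \eqref{smp} applies.
\end{proof}

\begin{rmk}
For odd $m$ the function $p$ has no $m$-convex minorant, and we recover two-sided extension. For $m=2,4$ there are no critical configurations, and $P$ alone decides. Higher order terms first matter for $m=6$.
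\end{rmk}

\section{Phragm\'en--Lindel\"of estimates and some consequences}\label{s3}
In this section $S$ is the region, near the origin, between two arcs on which $\theta$ is a Puiseux series in $r$, with limits $\theta'<\theta''$. We assume that $A=\theta''-\theta'<\pi$. A \emph{subsector} is a set $\{\theta\in J\}$, for a nondegenerate compact interval $J\subset(\theta',\theta'')$.

\begin{lem}\label{PL}
Let $\psi$ be subharmonic near $\bar S\setminus\{0\}$ and bounded above.
\begin{enumerate}
\item[$(a)$] If $s<\pi/A$ and $\psi\le O(r^s)$, or $\psi\le o(r^s)$, on the sides of $S$, then the same bound holds on $S$.
\item[$(b)$] If $s\le\pi/A$ and $\psi\le-\epsilon r^s$ on the sides, then $\psi\le0$ on $S$ near $0$.
\item[$(c)$] If $\psi\le0$ on $S$ and $\psi\not\equiv0$, then $\psi\le-\epsilon r^{\pi/A}$ on each subsector.
\item[$(d)$] The conclusion of $(c)$ also holds if $\psi\le Cr^\lambda$ on $S$, with $\lambda>\pi/A$, and $\psi\le-\epsilon r^{\lambda'}$ on some subsector, with $\lambda'<\lambda$.
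\end{enumerate}
\end{lem}
\begin{proof}
The corner of $S$ is Dini-smooth. By \cite[Theorem~3.9]{Pom} there is a conformal coordinate $\tau$ in which $S$ is, near $0$, the upper half-plane, with $|\tau|\asymp r^{\pi/A}$ and $\arg\tau=\pi(\theta-\theta')/A+o(1)$. We bound $\psi$ by its Poisson integral on a half-disc of radius $\rho$. For $|\tau|\le\rho/2$, the kernel on the diameter is $\le C\im\tau/|t-\tau|^2$, and is comparable to this for $|t|\le3\rho/4$. The harmonic measure of a fixed arc of the semicircle is comparable to $\im\tau/\rho$. Moreover
\[
 \int_{-\rho}^{\rho}\frac{|t|^\sigma\im\tau}{|t-\tau|^2}\,dt\quad
 \begin{cases}
 \asymp|\tau|^\sigma&\text{if $0<\sigma<1$},\\
 \ge\epsilon\im\tau\,\log(\rho/|\tau|)&\text{if $\sigma=1$},\\
 \le C\rho^{\sigma-1}\im\tau&\text{if $\sigma>1$, on subsectors.}
 \end{cases}
\]
The first two lines, with $\sigma=sA/\pi$, give $(a)$ and $(b)$, because the semicircle contributes at most $C\im\tau$. Statement $(c)$ is Hopf's lemma. For $(d)$, set $\sigma=\lambda A/\pi$ and $\sigma'=\lambda'A/\pi$. On a subsector we obtain $\psi\le(C\rho^\sigma-\epsilon\rho^{\sigma'})\im\tau/\rho$, and it suffices to fix $\rho$ small.
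\end{proof}

If $\psi\le Cr^s$ on $S$, or on a punctured disc, its \emph{indicator of order $s$} is
\[
 h(\theta)=\limsup_{r\to0}r^{-s}\psi(re^{i\theta}).
\]
We apply $(a)$, on narrow sectors, to the differences between $\psi$ and the functions $\im(bz^s)$. This gives the classical facts that $h$ is either $s$-convex or identically $-\infty$, and that the upper limit is locally uniform in $\theta$. In particular, by \eqref{smp},
\begin{equation}\label{neg}
 h\le0,\quad h\not\equiv0\quad\Longrightarrow\quad\psi\le-\epsilon r^s\ \text{ on each subsector.}
\end{equation}

\section{Convex cones of piecewise sinusoids}\label{s4}
Here we show that the tests are the only obstructions to the linear problem which arises at a given order. When two consecutive rays make the angle $\pi/s$, the solution may need logarithms. We obtain it as a residue with respect to the exponent.

\begin{prop}\label{LP}
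Let $K=\{\theta_1<\dots<\theta_N\}$, with $d(K)\le\pi/s$ and $s>m$. Let $c\in\R^N$ satisfy $\langle\mu^T,c\rangle\ge0$ for all $s$-triples $T\subset K$. Then there are $G_j=z^sQ_j(\log z)$, for $1\le j<N$, with polynomials $Q_j$, and real polynomials $X_1,\dots,X_N$, such that:
\begin{enumerate}
\item[$(a)$] $\im G_j(re^{i\theta_n})=r^sX_n(\log(1/r))$ for $n=j,j+1$;
\item[$(b)$] $c_j-X_j$ is zero or has a positive leading coefficient;
\item[$(c)$] either $G_j=G_{j-1}$, or $G_j-G_{j-1}$ has the form \eqref{kink}, with $\vartheta=\theta_j$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\lambda<s$ close to $s$. Then $d(K)<\pi/\lambda$, no two points of $K$ are at distance $\pi/\lambda$, and the $s$-triples in $K$ are those with $d(T)<\pi/\lambda<\ell(T)$. Each $x\in\R^N$ is the restriction to $K$ of a unique continuous function which is a $\lambda$-sinusoid $\im(a_je^{i\lambda\theta})$ on each $[\theta_j,\theta_{j+1}]$. Let $\kappa_j(x)$ be the jump of its derivative at $\theta_j$. Since $\langle\mu^T(\lambda),c\rangle\ge-C(s-\lambda)$, the vector $y$ with
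\[
 y_j=C+c_j/(s-\lambda)
\]
satisfies $\langle\mu^T(\lambda),y\rangle\ge0$ for all $s$-triples. We claim that the system
\begin{equation}\label{sys}
 \kappa_j(x)\ge0\quad(1<j<N),\qquad x_j\le y_j\quad(1\le j\le N)
\end{equation}
is solvable.

By Farkas' lemma we have to check that $\langle\mu,y\rangle\ge0$ whenever $\mu\ge0$ and $\sum g_j\kappa_j(x)=\langle\mu,x\rangle$ for all $x$, with $g_j\ge0$. Let $g\ge0$ be the piecewise sinusoid with values $g_j$ at $\theta_2,\dots,\theta_{N-1}$ which vanishes outside $(\theta_1,\theta_N)$. Integration by parts shows that $\mu_j$ is the jump of $g'$ at $\theta_j$. For each $s$-triple $T$ there is such a function $g^T$, positive exactly in the interior of $I_T$, whose jumps are $\mu^T(\lambda)$. So it suffices to write $g$ as a nonnegative combination of the $g^T$.

Let $g\ne0$, and let $(\theta_a,\theta_e)$ be the first component of $\{g>0\}$. Then $\mu_a,\mu_e>0$. As the jumps are nonnegative, $\lambda g\ge\mu_a\sin\lambda(\theta-\theta_a)$ up to $\theta_a+\pi/\lambda$, and hence $\theta_e>\theta_a+\pi/\lambda$. Let $\theta_b$ be the last point of the support of $\mu$ before $\theta_a+\pi/\lambda$, and $\theta_c$ the first one after it. Between them $g$ is a positive sinusoid. Thus $\theta_c-\theta_b<\pi/\lambda$, and in particular $\theta_b>\theta_a$. Therefore $T=\{\theta_a,\theta_b,\theta_c\}$ is an $s$-triple. We subtract from $g$ the largest multiple of $g^T$ which keeps all $g_j$ and $\mu_j$ nonnegative. This decreases the number of nonzero ones, and the claim follows by induction.

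The coefficients of \eqref{sys} are real meromorphic germs at $\lambda=s$. These germs form a field, ordered by their sign for $\lambda<s$, over which Farkas' lemma holds. A certificate of unsolvability over this field would give one for each $\lambda<s$ close to $s$. Hence \eqref{sys} has a meromorphic solution $x(\lambda)$. We define
\[
 G_j(z)=-\Res_{\lambda=s}a_j(\lambda)z^\lambda,\qquad r^sX_j(\log(1/r))=-\Res_{\lambda=s}x_j(\lambda)r^\lambda .
\]
Then $(a)$ is clear. For $l\ge0$ we have
\[
 -\Res_{\lambda=s}(s-\lambda)^{-l-1}r^\lambda=r^s(\log(1/r))^l/l!\,.
\]
So a nonnegative germ yields either zero or a polynomial with a positive leading coefficient. Applied to $y_j-x_j$ this gives $(b)$. Applied to $\kappa_j/\lambda$ it gives $(c)$, because $a_j-a_{j-1}=\lambda^{-1}\kappa_je^{-i\lambda\theta_j}$.
\end{proof}

\section{Holomorphic extension - Sufficiency}\label{s5}
In this section we prove that $(i)$ implies $(ii)$. We begin with a standard construction, valid in any dimension.

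\begin{lem}\label{star}
If a smooth hypersurface $\{v=\varphi(z,u)\}$ through $0\in\C^n$ does not have property $(E)$, then there are a neighborhood $U$ of $0$ and a pseudo-convex open set $D\subset U$ with $U\cap\Omega^+\subset D$ and $0\notin D$.
\end{lem}
\begin{proof}
Let $f$ be a function which does not continue. Choose $\delta>0$ and a ball $B$ about $0$, in the variables $(z,u)$, such that $|\varphi|<\delta$ on $B$ and $f$ is holomorphic on $\{(z,u)\in B,\ \varphi<v<4\delta\}$. This domain lifts to the Riemann domain of existence $X$ of $f$, on which minus the logarithm of the boundary distance is plurisubharmonic.

Let $U=\{(z,u)\in B,\ |v|<\delta\}$. Let $D$ be the set of $(z,w)\in U$ for which the segment from $(z,w+2i\delta)$ to $(z,w)$ lifts to $X$. It is open, it contains $U\cap\Omega^+$, and $f$ continues to it. Hence $0\notin D$. The maximum, along the lifted segment, of minus the logarithm of the boundary distance is a continuous plurisubharmonic function on $D$. It tends to $+\infty$ at $U\cap\partial D$. As $U$ is convex, $D$ is pseudo-convex.
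\end{proof}

\begin{prop}\label{nec}
Let $M$ be given by \eqref{M}. If there are $U$ and $D$ as in Lemma~\ref{star}, then $(ii)$ holds.
\end{prop}
Before the proof, we attach a subharmonic function to each curve. The set $\Sigma=U\setminus D$ contains $0$ and lies in $\{v\le\varphi\}$. Since $D$ is pseudo-convex, plurisubharmonic functions satisfy the local maximum principle on $\Sigma$ (see \cite{Sl81}). We may take the $\delta_0$ of Lemma~\ref{est} so small that $\{0\}\times\{|w|\le\delta_0\}\subset U$. There is $\epsilon_0>0$ such that $\chi(w-H(z))<-\epsilon_0$ on $\Sigma\cap\{|w|=\delta_0\}$ for small $r$. We set
\[
 \psi_H(z)=\max\big(\{-\epsilon_0\}\cup\{\chi(w-H(z))\mid(z,w)\in\Sigma,\ |w|\le\delta_0\}\big).
\]
This function is upper semicontinuous, and it is subharmonic. Indeed, suppose that $\psi_H\le\re f$ on the boundary of a small disc $\Delta$, for a holomorphic polynomial $f$. Then $-\epsilon_0\le\re f$ on $\Delta$. So $\chi(w-H)\le\re f$ at the points of $\Sigma$ on the boundary of $\Delta\times\{|w|<\delta_0\}$, and therefore also inside. By Lemma~\ref{est},
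\begin{equation}\label{upper}
 \psi_H\le\Gamma_H+C|\Gamma_H|^\alpha+Cr^{k+1}.
\end{equation}
If $H=az^m$, then $\psi_H$ is subharmonic on a full disc and $\psi_H(0)=0$.

For $|w|\ge\epsilon$ the values $\chi(w-H)$ on $\Sigma$ stay below a negative constant. Hence \eqref{chi} yields, on any set of points $z$,
\begin{equation}\label{transfer}
 \psi_{H+bz^s}\le-\epsilon r^s\quad\Longrightarrow\quad\psi_H\le\im(bz^s)-\tfrac12\epsilon r^s .
\end{equation}

Let $(K,H,s_0)$ be a critical configuration, and let $S_K$ be the region between the first and the last of its arcs $\gamma^H_j$. On these arcs $\psi_H\le o(r^{s_0})$, by \eqref{upper} and because $s_0\le k$. By Lemma~\ref{PL}$(a)$, applied between consecutive arcs, the same holds on $S_K$. We shall prove by induction that
\begin{equation}\label{inv}\tag{$*$}
 \text{the indicator of order $s_0$ of $\psi_H$ vanishes in the interior of $I_K$.}
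\end{equation}

\begin{lem}\label{triple}
Let $(K,H,s_0)$ satisfy \eqref{inv}, and let $s$ be its next order. If $c'_j$ are real numbers with $\psi_H\le(c'_j+o(1))r^s$ on $\gamma^H_j$ for all $j$, then $\langle\mu^T,c'\rangle\ge0$ for all $s$-triples $T\subset K$.
\end{lem}
\begin{proof}
Assume that the inequality fails for $T=\{\theta_a<\theta_b<\theta_c\}$. Choose $c''_j>c'_j$ with $\langle\mu^T,c''\rangle=0$. There is a harmonic function $V=O(r^s\log(1/r))$ which equals $c''_jr^s$ on the three rays. Indeed, if $\ell(T)<2\pi/s$, the values on $T$ of the $s$-sinusoids fill the plane orthogonal to $\mu^T$. If $\ell(T)=2\pi/s$, set $\zeta=ze^{-i\theta_a}$. The functions $\re\zeta^s$ and $\im(\zeta^s\log\zeta)$ give the vectors $(1,-1,1)$ and $(0,-\pi/s,2\pi/s)$, which span that plane.

On the three arcs $V=(c''_j+o(1))r^s$, so that $\psi_H-V\le-\epsilon r^s$ there. By Lemma~\ref{PL}$(b)$, applied on both sides of $\gamma^H_b$, we have $\psi_H-V\le0$ between $\gamma^H_a$ and $\gamma^H_c$. Set $\lambda'=\pi/\ell(T)<s$. By Lemma~\ref{PL}$(c)$ we obtain $\psi_H\le-\epsilon r^{\lambda'}$ on a subsector.

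Now fix $\lambda$ with $\max(\lambda',s_0)<\lambda<s$. Since $d(K)\le\pi/s$, Lemma~\ref{PL}$(a)$ gives $\psi_H\le Cr^\lambda$ on $S_K$. As $\pi/\ell(K)\le s_0<\lambda$, Lemma~\ref{PL}$(d)$ gives $\psi_H\le-\epsilon r^{s_0}$ on the subsectors of $S_K$. This contradicts \eqref{inv}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nec}]
Let $H=az^m$, and let $h$ be the indicator of order $m$ of $\psi_H$. By \eqref{upper} we have $h\le q_H$. The means of $\psi_H$ on circles about $0$ are nonnegative, so that $h\not\equiv-\infty$ by Fatou's lemma. Hence $h$ is $m$-convex. For $a=0$ we obtain a periodic minorant of $p$. By Lemma~\ref{base}, all configurations of level $m$ satisfy \eqref{inv}.

Let $(K,H,s_0)$ satisfy \eqref{inv}. Its next order $s$ is $\le k$, so that \eqref{upper} gives $\psi_H\le(c_j+o(1))r^s$ on $\gamma^H_j$. By Lemma~\ref{triple} the configuration passes its test.

Suppose that a successor $(K',H+bz^s,s)$ does not satisfy \eqref{inv}. Take $\theta_j\in K'$ in the interior of $I_{K'}$. By \eqref{neg} we have $\psi_{H+bz^s}\le-\epsilon r^s$ on a subsector about $\theta_j$. By \eqref{transfer},
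\[
 \psi_H\le(c_j-\tfrac12\epsilon+o(1))r^s\quad\text{on }\gamma^H_j .
\]
Thus Lemma~\ref{triple} still applies after $c_j$ has been decreased. This is impossible, because $\theta_j$ is binding. The induction is complete.
\end{proof}

\section{Holomorphic extension - Necessity}\label{s6}
\subsection*{Construction of a supporting fan}
We assume that $(ii)$ holds, and refine a piecewise harmonic minorant of $P$ order by order.

\begin{defn}
Let $I$ be a compact interval, $H$ a curve with $q_H\ge0$ near $I$, and $m\le s_0\le k$. A zero $\theta_j\in I$ of $q_H$ is \emph{slack} if $e_j^H\ge\epsilon r^{s_0}$, and \emph{tight} if $e_j^H=O(r^{s_0+\delta})$ for some $\delta>0$. A \emph{cluster} is a maximal set of tight zeros in which consecutive points are at distance $<\pi/s_0$. We call $(I,H,s_0)$ a \emph{stage} if every zero in $I$ is slack or tight, and if $(K,H,s_0)$ is a critical configuration for each $s_0$-critical cluster $K$.
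\end{defn}

\begin{lem}\label{stage}
For each stage $(I,H,s_0)$ there is a fan over $I$ whose curves are all of the form $H+o(r^{s_0})$.
\end{lem}
\begin{proof}
We argue by induction on the greatest length of a chain of successors issuing from a critical cluster of the stage. This is finite by Lemma~\ref{finite}. The induction hypothesis is only used for critical clusters.

Choose $s_0<s_1<s_2<s_0+1$, with $s_2$ so close to $s_0$ that $e^H_j=o(r^{s_2})$ at all tight zeros, that the non-critical clusters have length $<\pi/s_2$, and that the next orders of the critical clusters exceed $s_2$. Away from the zeros of $q_H$ we have $\Gamma_H\ge\epsilon r^m$. By \eqref{lin}, after adding $o(r^{s_0})$ to $H$, the bound \eqref{below} can only fail near tight zeros.

\emph{Separation of the clusters.} Two consecutive clusters are at distance $\ge\pi/s_0$. We take an interval $[\vartheta,\vartheta+\pi/s_1]$ strictly between them, and use on it the curve $H+(ze^{-i\vartheta})^{s_1}$. It overtakes $H$ at $\vartheta$ and is overtaken by $H$ at $\vartheta+\pi/s_1$. This remains true if $H$ is changed by $o(r^{s_1})$ on either side. So it suffices to find a fan, with curves $H+o(r^{s_1})$, over an interval $I'$ containing at most one cluster $K$. If there is no cluster, we take $H$ itself.

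\emph{Non-critical clusters.} Let $\vartheta$ be the midpoint of $I_K$. The single curve $H-i(ze^{-i\vartheta})^{s_2}$ is a fan over $I'$. Indeed, its height exceeds $\Gamma_H$ by $r^{s_2}(\cos s_2(\theta-\vartheta)+o(1))$, and the cosine is positive on $I_K$.

\emph{Critical clusters.} Let $s$ and $c$ be as in Definition~\ref{conf}. We slightly decrease $c_j$ at all points which are not binding. The resulting vector $c'$ still satisfies all the inequalities of the test. We apply Proposition~\ref{LP} to $c'$. We use $H+G_j$ on $[\theta_j,\theta_{j+1}]$, extend the first and the last of these curves over the rest of $I'$, and merge adjacent intervals with equal $G_j$. This divides $I'$ into intervals $I''$, with curves $H+G$, each overtaking the previous one.

We claim that each $(I'',H+G,s)$ is a stage. The zeros which were slack remain slack. Let $\theta_j\in K\cap I''$, and fix $\delta$ with $0<m\delta<\min(1,s-m)$. For $|\theta-\theta_j|\ge r^\delta$, near $\theta_j$, both $\Gamma_H$ and $\Gamma_{H+G}$ are $\ge\epsilon r^{m+m\delta}$. So their minima are attained where $|\theta-\theta_j|\le r^\delta$, and \eqref{lin} gives, for some $\delta'>0$,
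\[
 e_j^{H+G}=r^s\big(c_j-X_j(\log(1/r))\big)+O(r^{s+\delta'}).
\]
By Proposition~\ref{LP}$(b)$, the point $\theta_j$ is slack unless $X_j\equiv c'_j=c_j$. In this case it is tight and binding.

Let $K'$ be an $s$-critical cluster in $I''$. Then $\im G$ is a constant multiple of $r^s$ on two rays which make an angle $<\pi/s$. Looking at the highest power of $\log r$, we see that $G$ contains no logarithm. Thus $G=bz^s$, and $(K',H+G,s)$ is a successor of $(K,H,s_0)$. This proves the claim.

By induction each $I''$ carries a fan with curves $H+G+o(r^s)$. Such changes do not affect \eqref{kink} at the endpoints of $I''$. So these fans join into one over $I'$, and its curves are $H+o(r^{s_1})$.
\end{proof}

\begin{prop}\label{fan}
If $(ii)$ holds, then $M$ has a supporting fan.
\end{prop}
\begin{proof}
Let $h\le p$ be periodic and $m$-convex. We take supporting sinusoids of $h$ at the points of a periodic grid of mesh $<\pi/m$. Between consecutive grid points we replace $h$ by the maximum of the two corresponding sinusoids. We obtain a continuous periodic piecewise sinusoid $\tilde h\le p$, whose derivative has nonnegative jumps.

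We may assume that some jump is positive. Otherwise $\tilde h$ is a sinusoid, and $p-\tilde h$ has at most $m$ zeros in a period. Then $p>\tilde h$ on some interval $[\vartheta,\vartheta+\pi/m]$, on which we add $\epsilon\sin m(\theta-\vartheta)$ to $\tilde h$.

The positive jumps divide a period into intervals $I$. On each of them $\tilde h=\im(ae^{im\theta})$, and this sinusoid is $\le p$ near $I$. Each $(I,az^m,m)$ is a stage, in which all zeros are tight, and each curve $az^m$ overtakes the previous one. The fans given by Lemma~\ref{stage} join into a supporting fan.
\end{proof}

\subsection*{Singular $CR$ distributions}
\begin{prop}\label{sing}
Assume that $M$ has a supporting fan. Then there is a holomorphic function $F$, defined near $\{v\ge\varphi\}\setminus\{0\}$ in a neighborhood of $0$, which has polynomial growth on $\Omega^+$ and whose boundary value on $M$ is not smooth at $0$. In particular $(E)$ fails, and this $CR$ distribution does not extend to $\Omega^-$.
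\end{prop}
\begin{proof}
The functions $\rho_j(z,w)=\chi(H_j(z)-w)$ are plurisubharmonic. By \eqref{chi},
\[
 \rho_{j+1}-\rho_j=\im(H_{j+1}-H_j)+o(|H_{j+1}-H_j|)\quad\text{as }(z,w)\to0 .
\]
Fix a small $\epsilon>0$. By \eqref{kink}, near the origin this difference is negative for $\theta=\vartheta_j-\epsilon$ and positive for $\theta=\vartheta_j+\epsilon$. Set $\rho=\max(\rho_j,\rho_{j+1})$ for $|\theta-\vartheta_j|\le\epsilon$, and $\rho=\rho_j$ for the remaining $\theta\in[\vartheta_{j-1},\vartheta_j]$, cyclically in $j$. Then $\rho$ is plurisubharmonic for $z\ne0$. It extends continuously by $\rho(0,w)=\chi(-w)$, and so it is plurisubharmonic on a ball about $0$.

We have $\rho(0)=0$. By Lemma~\ref{est} and \eqref{below}, $\rho<0$ at all other points of $\{v\ge\varphi\}$ close to $0$. Hence $D=\{\rho<0\}$ is pseudo-convex and contains these points, but not $0$.

By Skoda's theorem \cite{Sk72} there are holomorphic $F_1,F_2$ on $D$, bounded by a negative power of the distance from $\partial D$, with
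\[
 zF_1+wF_2=1 .
\]
They have polynomial growth on $\Omega^+$, and their boundary values satisfy the same identity. So these are not both smooth at $0$. Finally, a distribution which is a boundary value from both sides is the restriction of a holomorphic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{H}]
Lemma~\ref{star} and Proposition~\ref{nec} give $(i)\Rightarrow(ii)$. Proposition~\ref{fan} gives $(ii)\Rightarrow(iii)$, and Proposition~\ref{sing} gives $(iii)\Rightarrow(i)$. Conditions $(ii)$ and $(iii)$ only involve $\varphi_k$.

If $(c)$ holds, then $(E)$ holds on both sides, and the jump decomposition yields $(b)$. Clearly $(b)$ implies $(a)$. If $(c)$ fails, Proposition~\ref{sing}, applied on one of the two sides, gives a $CR$ distribution with singular support $\{0\}$.
\end{proof}

\section{Examples and weak pseudo-concavity}\label{s7}
For a finite set $K\subset\R$ with $\ell(K)<\pi$, set
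\[
 P_K(z)={\prod}_{\theta_j\in K}\big(\im(e^{-i\theta_j}z)\big)^2 .
\]
The hypersurface $\{v=P_K\}$ does not have property $(E)$, as the function $1/w$ shows.

\begin{exam}
Let $K=\{\theta_1,\theta_2,\theta_3\}$, with $d(K)<\pi/6<\ell(K)$. Let $\varphi=P_K+Q(z)$, where $Q$ is a real homogeneous polynomial of even degree $s$, with $6<s\le\pi/d(K)$. By Lemma~\ref{base}, the only configurations of level $6$ are $(K,0,6)$ and its translates by multiples of $\pi$. We have $e_j^0=Q(e^{i\theta_j})r^s+o(r^s)$. So $(E)$ holds if $\sum\mu^K_jQ(e^{i\theta_j})<0$, and fails if this sum is positive.
\end{exam}

\begin{exam}\label{sharp}
Let $m=2n\ge6$, so that $k=m2^{n-2}$, and set $g=\pi/(k-1)$. For a small $\epsilon>0$ we choose $\theta_1<\dots<\theta_n$ with
\[
 \theta_n-\theta_{n-1}=\theta_{n-1}-\theta_{n-2}=g,\qquad\theta_{j+1}-\theta_j=(1-\epsilon)(\theta_n-\theta_{j+1})\quad(j\le n-3).
\]
The sets $K_j=\{\theta_j,\dots,\theta_n\}$, for $j\le n-2$, have $\ell(K_j)=2g(2-\epsilon)^{n-2-j}$ and $d(K_j)\le\ell(K_j)/2$. In particular $K_1$ is $m$-critical. We claim that $(E)$ holds for
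\[
 \varphi=P_{K_1}-|z|^{k-2}.
\]
For $H=0$ all the series $e_j^H$ equal $-r^{k-2}$. Let $j\le n-3$, and suppose that $K_j$, with $H=0$, is part of a critical configuration. Its next order is $s=\pi/(\theta_{j+1}-\theta_j)<k-2$, and $c=0$. For $j+1<l<n$ the sets $\{\theta_{j+1},\theta_l,\theta_n\}$ are $s$-triples with positive weights. So all points of $K_{j+1}$ are binding, and $(K_{j+1},0,s)$ is a successor.

Starting from $(K_1,0,m)$ we thus reach $K_{n-2}$. Its next order is $k-2$, it is a $(k-2)$-triple, and $c=(-1,-1,-1)$. The test fails, and the claim follows. Hence the Taylor polynomial of degree $k(m)-3$ does not determine $(E)$.

For this $\varphi$ extension also holds on the other side. Indeed $-p$ has a negative mean, while periodic $m$-convex functions have a nonnegative one.
\end{exam}

\subsection*{Weakly pseudo-concave hypersurfaces}
Let $M=\{v=\varphi(z)\}$ be as in \eqref{M}, with $\varphi$ independent of $u$, and let $2l>k(m)$. Let $\beta$ be a smooth real function on $\C^{2q}$ whose complex Hessian has everywhere $q$ positive and $q$ negative eigenvalues. We consider
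\[
 \tilde M=\{(z,\eta,w)\in\C\times\C^{2q}\times\C\mid v=\varphi(z)+|z|^{2l}\beta(\eta)\}.
\]
Restricting the Levi form to the directions of $\eta$, we see that it is nowhere definite, and that $\tilde M$ is strongly $q$-pseudo-concave where $z\ne0$.

\begin{prop}\label{weak}
The hypersurface $\tilde M$ has property $(H)$ near $0$ if and only if $M$ satisfies condition $(c)$ of Corollary~\ref{H}.
\end{prop}
\begin{proof}
Assume $(c)$. Where $z\ne0$, the Levi form is indefinite and $CR$ distributions extend to full neighborhoods by Lewy's theorem. Suppose that extension to one side fails at a point $(0,\eta_0,u_0)$. By translation we may take $u_0=0$. We intersect the set $D$ of Lemma~\ref{star} with the plane $\{\eta=\eta_0\}$. The intersection is pseudo-convex, and the slice of $\tilde M$ has the same $k$-jet as $M$. Then Proposition~\ref{nec} contradicts $(c)$.

If $(c)$ fails, then $M$ has a supporting fan on one side. Lemma~\ref{est} holds uniformly for all slices with $\eta$ bounded, because $2l\ge k+1$. So the function $F$ of Proposition~\ref{sing}, regarded as independent of $\eta$, has a boundary value on $\tilde M$ which is not smooth at $0$.
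\end{proof}

\begin{cor}
For every even $m\ge6$ and every $q\ge1$ there are two real algebraic hypersurfaces of $\C^{2q+2}$ with the following properties. They have no definite Levi form, are strongly $q$-pseudo-concave outside $\{z=0\}$, and are of type $m$ along $\{z=0\}$. Their equations agree there up to order $m2^{m/2-2}-3$. One of them has property $(H)$ near $0$ and the other does not.
\end{cor}
\begin{proof}
We apply Proposition~\ref{weak}, with a Hermitian form $\beta$, to the polynomials $P_{K_1}-|z|^{k-2}$ and $P_{K_1}$ of Example~\ref{sharp}.
\end{proof}

\end{document}
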